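\documentclass{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm, stmaryrd}
\usepackage{tikz}
\usepackage[left=2.25cm, right=2.25cm, top=3cm, bottom=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\enc}[1]{\llbracket #1 \rrbracket}
\newcommand{\co}[1]{\overline{#1}}
\newcommand{\out}[2]{\overline{#1}\langle #2 \rangle}
\newcommand{\test}[1]{\langle #1 \rangle}
\newcommand{\ann}[1]{\checkmark\!\langle #1 \rangle}
\newcommand{\step}{\longmapsto}
\newcommand{\steps}{\Longmapsto}
\newcommand{\nil}{\mathbf{0}}
\newcommand{\J}{\mathsf{J}}
\newcommand{\Reg}{\mathsf{Reg}}
\newcommand{\Pub}{\mathsf{Pub}}
\newcommand{\Sub}{\mathsf{Sub}}
\newcommand{\Root}{\mathsf{Root}}
\newcommand{\Up}{\mathsf{Up}}
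\newcommand{\Wait}{\mathsf{Wait}}
\newcommand{\Hold}{\mathsf{Hold}}
\newcommand{\Chk}{\mathsf{Check}}
\newcommand{\Fail}{\mathsf{Fail}}
\newcommand{\get}{\mathit{get}}
\newcommand{\link}{\mathit{link}}
\newcommand{\up}{\mathit{up}}

\title{On the Expressiveness of Polyadic Synchronisation and Joins:\\ Mixed Choice Collapses Both Hierarchies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Polyadic synchronisation extends the $\pi$-calculus by channels that consist of several names, and joins extend it by steps that involve several senders. Longer channels and larger joins are commonly held to be strictly more expressive. Within Gorla's framework for encodings, this has been proved only under extra assumptions on the equivalence of the target language, and the general case was left open. We settle it by showing that both hierarchies collapse. Channels of unbounded length and joins of any fixed size have a valid encoding into the monadic $\pi$-calculus with mixed choice and match, and also into the match-free calculus with channels of length two. The encoding is homomorphic for parallel composition and relates each term to its translation by a divergence-sensitive weak reduction bisimilarity. It rests on the feature that Peters and Yoshida found missing in mixed sessions: a choice that can communicate with a copy of itself. We also prove that this feature is necessary. Without it, no valid encoding that is homomorphic for parallel composition lowers the length of channels, whatever equivalence is chosen.
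\end{abstract}


\section{Introduction}
\label{sec:intro}

Since Palamidessi separated mixed from separate choice \cite{palamidessi03}, variants of the $\pi$-calculus have been ranked by how much they can do in one atomic step. Two infinite hierarchies came out of this line of work. The first, due to Carbone and Maffeis \cite{carboneMaffeis03}, concerns \emph{polyadic synchronisation}. In the calculus $\pi_d$ a channel is a vector of at most $d$ names, and two processes communicate only if their vectors agree. The second, studied in \cite{laneveVitale10, givenWilsonLegay15}, concerns \emph{joins}, in which one receiver consumes up to $n$ outputs at once. In both cases the obvious implementation takes one name or one output at a time and backs off on failure. It can back off forever.

Such comparisons are usually made with the five criteria of Gorla \cite{gorla10}: compositionality, name invariance, operational correspondence, divergence reflection, and success sensitiveness. An encoding that meets them is called \emph{valid}. The criteria have an equivalence $\asymp$ on the target language as a parameter. Gorla proves that the levels of polyadic synchronisation are distinct under additional assumptions on $\asymp$, for instance that it never relates a stuck term to one that can move. He leaves open whether his separation results hold for the five criteria alone. The separation of joins from binary communication in \cite{givenWilsonLegay15} uses the same assumption. It implies that the translation of a stuck term is stuck, and so it excludes every protocol that has to look at a potential partner before rejecting it.

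We show that the answer is negative for both hierarchies, and that it stays negative if parallel composition must be translated homomorphically.

The feature that our encoding needs also figures in a result on session types. Peters and Yoshida \cite{petersYoshida22} proved that the choice of mixed sessions is weaker than that of the $\pi$-calculus, although it combines inputs and outputs. They traced this to the fact that a session choice sits on one endpoint of a channel and can only meet choices on the opposite endpoint. They also observed that their separation disappears once two choices on the same endpoint may communicate. We call a choice such as $\out{a}{v}.P + a(x).Q$, which can communicate with a copy of itself, \emph{self-dual}. With self-dual choices, any two groups of processes that use a name can find each other and merge. A process then never has to back off, because a group remembers whom it has met. Without them, two groups can end up offering the same actions and never meet.

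\begin{center}
\begin{tikzpicture}
	\node (J) at (0, 1.5) {$\pi_\omega$, $\J_n$};
	\node (m) at (-1.2, 0) {$\pi^=$};
	\node (two) at (1.2, 0) {$\pi_2$};
	\node (hi) at (6, 1.5) {$\pi_{d+1}$};
	\node (lo) at (6, 0) {$\pi_d$ without self-dual choice};
	\path[->, thick] (J) edge (m) (J) edge (two);
	\path[->, dashed] (hi) edge node {$\times$} (lo);
\end{tikzpicture}
\end{center}

The picture shows our results. Here $\pi_\omega$ has channels of every length, $\J_n$ has joins of size at most $n$, and $\pi^=$ is the monadic $\pi$-calculus with mixed choice and match. In \S~\ref{sec:separation} we prove by a counting argument that every homomorphic valid encoding from $\pi_{d+1}$ into $\pi_d$ has to use a self-dual choice (dashed arrow). In \S~\ref{sec:encoding} we prove the main result, a homomorphic valid encoding of $\pi_\omega$ and of each $\J_n$ into $\pi^=$ and into $\pi_2$ (solid arrows). The source may use mixed choice and arbitrary replication. The encoding needs no top-level context, no mismatch, and no order on names.


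\section{Technical Preliminaries: Joins, Polyadic Synchronisation, and Encodability Criteria}
\label{sec:prelim}

We assume a countably infinite set of names $a, b, v, x, y, \ldots$ and write $\tilde{x}$ for finite sequences. Terms are taken up to $\alpha$-conversion. A \emph{transition system} is a set of states with a step relation $\step$ and predicates $P{\downarrow_\beta}$, called \emph{barbs}. We write $\steps$ for the reflexive and transitive closure of $\step$, and $P{\Downarrow_\beta}$ if $P \steps P'$ for some $P'$ with $P'{\downarrow_\beta}$. A state is \emph{stuck} if it has no step, and it \emph{diverges} if it has an infinite sequence of steps.

\begin{definition}[Bisimulation]
\label{def:bisim}
	A relation $\mathcal{R}$ between two transition systems is a (divergence-sensitive, weak reduction) \emph{bisimulation} if for all $(P, Q) \in \mathcal{R}$:
	\begin{itemize}
		\item if $P \steps P'$ then $Q \steps Q'$ for some $Q'$ with $(P', Q') \in \mathcal{R}$, and symmetrically;
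		\item $P{\Downarrow_\beta}$ iff $Q{\Downarrow_\beta}$, for every $\beta$;
		\item $P$ diverges iff $Q$ diverges.
	\end{itemize}
	We write $P \approx Q$ if some bisimulation contains $(P, Q)$.
\end{definition}

The composition of two bisimulations is a bisimulation, and $\approx$ is an equivalence.

\subsection{The Pi-Calculus with Joins}

The calculus $\J$ is given by the following grammar, where $I$ is finite and $j \geq 0$:
\begin{align*}
	\alpha &::= \out{a}{\tilde{v}} \;\;\big|\;\; \{ a_1(\tilde{x}_1), \ldots, a_j(\tilde{x}_j) \}[\psi] && \text{Prefixes}\\
	P &::= \textstyle\sum_{i \in I} \alpha_i.P_i \;\;\big|\;\; P \mid P \;\;\big|\;\; (\nu x)P \;\;\big|\;\; [x = y]P \;\;\big|\;\; {!P} \;\;\big|\;\; \ann{\tilde{v}} && \text{Processes}
\end{align*}
The second prefix is a \emph{join of size $j$}. Its \emph{guard} $\psi$ is a finite conjunction of equations between names, omitted if empty. The names in $\tilde{x}_1, \ldots, \tilde{x}_j$ are pairwise distinct, differ from the $a_i$, and are bound in $\psi$ and in the continuation. We write $\tau$ for $\{\}$, $a(\tilde{x})$ for $\{a(\tilde{x})\}$, and $\nil$ for the empty choice.

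Structural congruence $\equiv$ is generated by the commutative monoid laws for $\mid$ and $\nil$, the usual laws of restriction \cite{sangiorgiWalker01}, ${!P} \equiv P \mid {!P}$, and $[x = x]P \equiv P$. Steps are generated by the axiom
\begin{equation}
\label{eq:join}
	\big( \{ a_1(\tilde{x}_1), \ldots, a_j(\tilde{x}_j) \}[\psi].P_0 + M_0 \big) \mid \prod_{i=1}^{j} \big( \out{a_i}{\tilde{v}_i}.P_i + M_i \big) \;\step\; P_0\sigma \mid \prod_{i=1}^{j} P_i
\end{equation}
and closure under parallel composition, restriction, and $\equiv$. In (\ref{eq:join}), each $\tilde{v}_i$ has the length of $\tilde{x}_i$, the substitution $\sigma$ replaces each $\tilde{x}_i$ by $\tilde{v}_i$, and $\psi\sigma$ must hold.

The term $\ann{\tilde{v}}$ announces the result $\tilde{v}$ to an observer. Announcements are our barbs: $P{\downarrow_{\tilde{v}}}$ if $P \equiv \ann{\tilde{v}} \mid P'$ for some $P'$. No step removes a barb. Gorla's success constant $\checkmark$ is the empty announcement.

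We write $\J_n$ for the fragment with joins of size at most $n$. The \emph{$\pi$-calculus with mixed choice and match}, $\pi^=$, is the fragment with the prefixes $\out{a}{v}$, $a(x)$, and $\tau$.

\subsection{Polyadic Synchronisation}

The calculus $\pi_d$ has mixed choice, no match, and the prefixes $\tau$, $\out{a_1 \cdots a_l}{v}$, and $a_1 \cdots a_l(x)$ for $1 \leq l \leq d$. An output and an input communicate if their channels are equal as vectors. The union of all $\pi_d$ is $\pi_\omega$. We regard $\pi_\omega$ as a fragment of $\J_1$ by reading
\[
	\out{a_1 \cdots a_l}{v} \;\text{ as }\; \out{a_1}{a_2, \ldots, a_l, v}
	\qquad \text{and} \qquad
	a_1 \cdots a_l(x) \;\text{ as }\; \{ a_1(y_2, \ldots, y_l, x) \}[y_2 = a_2 \wedge \ldots \wedge y_l = a_l].
\]
This reading preserves and reflects single steps.

\subsection{Encodings and Quality Criteria}

An encoding $\enc{\cdot}$ maps source terms $S$ to target terms $T$. It comes with a \emph{renaming policy} $\varphi$, which assigns to the source names pairwise disjoint tuples of target names, all of the same length. For a substitution $\sigma$ on source names, let $\sigma'$ map each $\varphi(a)$ to $\varphi(\sigma(a))$ and fix all other names. An equivalence on target terms \emph{respects success} if it never relates a term that can reach $\checkmark$ to one that cannot.

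\begin{definition}[Valid Encoding, \cite{gorla10}]
\label{def:valid}
	Let $\asymp$ be an equivalence that respects success. An encoding is \emph{valid} with respect to $\asymp$ if it satisfies:
	\begin{description}
		\item[Compositionality:] $\enc{\mathrm{op}(S_1, \ldots, S_m)} = C[\enc{S_1}, \ldots, \enc{S_m}]$ for a context $C$ that depends only on the operator and on the free names of $S_1, \ldots, S_m$.
		\item[Name Invariance:] $\enc{S\sigma} = \enc{S}\sigma'$ if $\sigma$ is injective, and $\enc{S\sigma} \asymp \enc{S}\sigma'$ otherwise.
		\item[Operational Correspondence:] If $S \steps S'$ then $\enc{S} \steps \asymp \enc{S'}$ (completeness). If $\enc{S} \steps T$ then $S \steps S'$ and $T \steps \asymp \enc{S'}$ for some $S'$ (soundness).
		\item[Divergence Reflection:] If $\enc{S}$ diverges then $S$ diverges.
		\item[Success Sensitiveness:] $S$ can reach $\checkmark$ iff $\enc{S}$ can.
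	\end{description}
	It is \emph{valid} if this holds for some $\asymp$. It is \emph{homomorphic} if $\enc{S_1 \mid S_2} = \enc{S_1} \mid \enc{S_2}$ for all $S_1, S_2$.
\end{definition}


\section{Separating the Levels of Polyadic Synchronisation via Polarity}
\label{sec:separation}

We first determine what an encoding from $\pi_{d+1}$ into $\pi_d$ must look like. To make the result stronger, we give the target a conditional that reduces to one of two branches according to whether two names are equal. We call this calculus $\pi_d^{\mathrm{if}}$. Adding match as a structural law would not affect the proofs.

\begin{definition}[Self-Dual Choice, Port]
	A choice is \emph{self-dual} if it has an input and an output on the same channel. A \emph{port} of a term $T$ is a channel made of free names of $T$, together with a direction (input or output), such that some unguarded choice of $T$ has a summand on this channel in this direction.
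\end{definition}

Calculi with separate choice and asynchronous calculi have no self-dual choices. In mixed sessions, the two endpoints of a channel likewise prevent a choice from meeting its own copy \cite{petersYoshida22}. The next lemma is the consequence that we need. For $T = T'$ it is the observation that Gorla uses to separate mixed from separate choice \cite{gorla10}.

\begin{lemma}[Equal Ports]
\label{lem:ports}
	Let $T, T' \in \pi_d^{\mathrm{if}}$ be stuck and have the same ports. If $T$ has no unguarded self-dual choice, then $T \mid T'$ is stuck.
\end{lemma}

\begin{proof}
	A step of $T \mid T'$ has to be a communication between $T$ and $T'$. Its channel is an input port of one term and an output port of the other. Hence $T$ has both ports. They belong to different choices of $T$, since no unguarded choice of $T$ is self-dual. These two choices can communicate, but $T$ is stuck.
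\end{proof}

Over $N$ names there are $N^{d+1}$ source channels of length $d+1$, but only $O(N^d)$ target ports. So the ports of a stuck translation cannot say what its source term is waiting for.

\begin{theorem}[Self-Dual Choice is Necessary]
\label{thm:separation}
	Let $d \geq 1$. For every homomorphic valid encoding from $\pi_{d+1}$, or from its asynchronous choice-free fragment, into $\pi_d^{\mathrm{if}}$, some translation reaches a term with an unguarded self-dual choice.
\end{theorem}

\begin{proof}
	Suppose that no translation does. Fix a set $B_0$ of $d+1$ names, and let $B \supseteq B_0$ have $N$ elements. For a channel $\theta \in B^{d+1}$ let $O_\theta = \out{\theta}{b}$, where $b$ is the first name of $\theta$, and let $I_\theta = \theta(x).\checkmark$. For $A \subseteq B^{d+1}$ put
	\[
		S_A = \prod_{\theta \in A} O_\theta \;\mid\; \prod_{\theta \in B^{d+1} \setminus A} I_\theta .
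	\]
	The term $S_A$ is stuck and has no unguarded $\checkmark$. By divergence reflection, $\enc{S_A} \steps T_A$ for some stuck $T_A$. By success sensitiveness, $T_A$ has no unguarded $\checkmark$.

	We bound the number of ports. Let $F$ be the set of free names of the terms $\enc{O_\theta}$ and $\enc{I_\theta}$ with $\theta \in B_0^{d+1}$. It is finite and independent of $N$. Every $\theta \in B^{d+1}$ is the image of an element of $B_0^{d+1}$ under a permutation of $B$. By name invariance and homomorphism, the free names of $\enc{S_A}$ therefore lie in $F \cup \varphi(B)$. This set has at most $M = |F| + kN$ elements, where $k$ is the length of the tuples of $\varphi$. So there are at most $4^{dM^d}$ possibilities for the set of ports of $T_A$. For large $N$ this is less than $2^{N^{d+1}}$. Hence there are $A \neq A'$ such that $T_A$ and $T_{A'}$ have the same ports.

	By homomorphism, $\enc{S_A \mid S_{A'}} \steps T_A \mid T_{A'}$. This term is stuck by Lemma~\ref{lem:ports}, so it cannot reach $\checkmark$. By soundness, $T_A \mid T_{A'} \asymp \enc{S'}$ for some $S'$ with $S_A \mid S_{A'} \steps S'$. Since $A \neq A'$, the term $S_A \mid S_{A'}$ has a step, and each of its steps unguards $\checkmark$. Thus $S'$ can reach $\checkmark$, and so can $\enc{S'}$. This contradicts the assumption that $\asymp$ respects success.
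\end{proof}

In the proof, each half of the system has finished its own work, and the two halves cannot tell that they need each other. An encoding can escape only if a finished part keeps offering both an input and an output on some channel. The next section builds an encoding on exactly this behaviour.


\section{Encoding Joins and Polyadic Synchronisation into Mixed Choice}
\label{sec:encoding}

Fix $n \geq 1$. We encode $\J_n$ into $\pi^=$. The encoding has three parts.
\begin{description}
	\item[Finding partners.] Every output and every input of a join on a name $a$ starts a \emph{registry}, which is a self-dual choice on $a$. Two registries that meet merge, and each output of either one is introduced to each input of the other. A join that has been introduced to a fitting output for each of its inputs, and whose guard holds for them, yields a \emph{candidate} for a source step.
	\item[Deciding.] Every source choice owns a lock. A candidate unifies the locks of its participants, as in a union--find structure, and this excludes no other candidate. It then takes the single common lock and checks whether all participants are still unused.
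	\item[Replication.] Unboundedly many registries would merge forever. So a replication keeps a finite stock of at least $n + 1$ unused copies, and adds a copy whenever one is used.
\end{description}

\subsection{The Encoding Function}

We split the target names into two infinite sets, the source names and the \emph{auxiliary} names. The renaming policy is the inclusion of the former. All names introduced by the encoding are auxiliary. A prefix without an object passes a dummy name. We use three abbreviations, of which the first two are standard \cite{sangiorgiWalker01}.
\begin{description}
	\item[Tuples.] For $l \geq 2$, the summand $\out{x}{v_1, \ldots, v_l}.P$ stands for $\out{x}{w}.\out{w}{v_1}. \cdots .\out{w}{v_l}.P$, with a fresh $w$ restricted around the choice. The summand $x(y_1, \ldots, y_l).P$ stands for $x(w).w(y_1). \cdots .w(y_l).P$.
	\item[Recursion.] A recursive definition $X(\tilde{x}) = P$ stands for $!X(\tilde{x}).P$, and a call is an output on $X$. The name $X$ is restricted, and the replicated input is placed, at the outermost call.
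	\item[Tests.] The choice $\test{x = y}.P + M$ stands for $(\nu w)\big( [x = y]\co{w} \mid (w.P + M) \big)$, with a fresh $w$ for each test. For a conjunction $\psi$, the term $\test{\psi}.P$ performs the tests of $\psi$ one after another.
\end{description}
A \emph{node} $s$ is a tuple of five names $s^{\get}, s^{\link}, s^{\up}, s^\top, s^\bot$. We use $s, t, u$ for nodes, and $\test{t = u}$ compares their first components.

\begin{figure}[tp]
\begin{align*}
	\Reg(a, p, q) ={}& \out{a}{p, q} + a(p', q').(\nu p'' q'')\big( \out{q}{p'} \mid \out{q'}{p} \mid \Reg(a, p'', q'')\\
		& \hspace{9em} {}\mid {!p''(z)}.(\out{p}{z} \mid \out{p'}{z}) \mid {!q''(z)}.(\out{q}{z} \mid \out{q'}{z}) \big)\\
	\Pub(a; v_1, \ldots, v_l) ={}& (\nu p q)\big( \Reg(a, p, q) \mid {!p(e)}.(\nu w)\,\out{e}{w}.\out{w}{v_1}. \cdots .\out{w}{v_l}.w \big)\\
	\Sub(a; x_1, \ldots, x_l).Q ={}& (\nu p q e)\big( \Reg(a, p, q) \mid {!q(z)}.\out{z}{e} \mid {!e(w)}.w(x_1). \cdots .w(x_l).\co{w}.Q \big)
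	\\[1em]
	\Root(t) ={}& t^{\get} + t^{\link}(t').\Up(t, t') \hspace{4em} \Up(t, t') = {!\out{t^{\up}}{t'}}\\
	\Wait_c(t, \tilde{u}) ={}& \co{t^{\get}}.\Hold_c(t, \tilde{u}) + t^{\up}(t').\Wait_c(t', \tilde{u})\\
	\Hold_c(t, u, \tilde{u}) ={}& \test{t = u}.\big( \Root(t) \mid \Wait_c(t, \tilde{u}) \big) + \out{u^{\link}}{t}.\big( \Root(t) \mid \Wait_c(t, \tilde{u}) \big)\\
		& {}+ u^{\up}(u').\Hold_c(t, u', \tilde{u}) + t^{\link}(t').\big( \Up(t, t') \mid \Wait_c(t, u, \tilde{u}) \big)\\
	\Hold_c(t) ={}& \Chk_c^0(t)\\
	\Chk_c^i(t) ={}& s_i^\top.\Chk_c^{i+1}(t) + s_i^\bot.\big( \co{s_i^\bot} \mid \Fail_c^i(t) \big) + \textstyle\sum_{l < i} \test{s_l = s_i}.\Fail_c^i(t) \qquad (i \leq j)\\
	\Chk_c^{j+1}(t) ={}& \Root(t) \mid \textstyle\prod_{l \leq j} \big( \co{s_l^\bot} \mid \co{k_l} \big) \hspace{4em} \Fail_c^i(t) = \Root(t) \mid \prod_{l < i} \co{s_l^\top}
\end{align*}
\begin{gather*}
	\enc{\nil} = \nil \qquad \enc{\ann{\tilde{v}}} = \ann{\tilde{v}} \qquad \enc{P \mid Q} = \enc{P} \mid \enc{Q}\\
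	\enc{(\nu x)P} = (\nu x)\enc{P} \qquad \enc{[x = y]P} = \test{x = y}.\enc{P}\\
	\enc{!P} = (\nu g h)\Big( \textstyle\prod_{i=0}^{n} \co{g} \mid {!h}.\co{r} \mid (\nu r)\big( {!r}.(\co{g} \mid \co{h}) \mid {!g}.\enc{P} \big) \Big)\\
	\enc{\textstyle\sum_{i \in I} \alpha_i.P_i} = (\nu s_0)\big( \Root(s_0) \mid \co{s_0^\top} \mid \textstyle\prod_{i \in I} G(\alpha_i.P_i) \big) \qquad (I \neq \emptyset)
\end{gather*}
\begin{align*}
	G(\out{a}{\tilde{v}}.P) ={}& (\nu k)\big( \Pub(a; s_0, k, \tilde{v}) \mid {!k}.(\co{r} \mid \enc{P}) \big)\\
	G(\{ a_1(\tilde{x}_1), \ldots, a_j(\tilde{x}_j) \}[\psi].P) ={}& \Sub(a_1; s_1, k_1, \tilde{x}_1). \cdots .\Sub(a_j; s_j, k_j, \tilde{x}_j).\\
		& \quad \test{\psi}.(\nu k_0)\big( \Wait_c(s_0, \ldots, s_j) \mid {!k_0}.(\co{r} \mid \enc{P}) \big)
\end{align*}
\caption{The Encoding from $\J_n$ into $\pi^=$, where $c$ abbreviates $s_0, k_0, \ldots, s_j, k_j$.}
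\label{fig:encoding}
\end{figure}

The encoding is given in Figure~\ref{fig:encoding}. Only $\Reg$, $\Wait_c$, and $\Hold_c$ are recursive, the last two with one definition for each of the finitely many lengths of their argument list. The outputs $\co{s^\top}$ and $\co{s^\bot}$ are \emph{flags} that mark a choice as unused or used. The only free auxiliary name of a translation is $r$. There is no input on the free $r$ and it is never transmitted, so parallel components cannot use it to communicate.

The exchange on $w$ between $\Pub$ and $\Sub$ ends with a handshake in the reverse direction. If the two tuples differ in length, both sides eventually wait in the same direction, and $Q$ is never unguarded.

\begin{example}[Translation]
\label{exa:translation}
	The translation of
	\[
		\big( \out{a \cdot b}{v} \mid a \cdot b'(x).\checkmark \big) \mid \big( \out{a \cdot b'}{v} \mid a \cdot b(x).\checkmark \big)
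	\]
	starts four registries on $a$. Suppose that the two on the left merge, and so do the two on the right. On each side the input learns of the output and its guard fails. Each half is now stuck on its own, and the halves have the same ports, as in the proof of Theorem~\ref{thm:separation}. But the two remaining registries are self-dual. They merge, and this introduces the two matching pairs.

	In the translation of $\{a_1, a_2\}.P_1 \mid \{a_2, a_3\}.P_2 \mid \{a_3, a_1\}.P_3 \mid \co{a_1} \mid \co{a_2} \mid \co{a_3}$ there are three candidates. Each may first attach the node of its first output to its own node. Then each may hold its own lock and ask for that of its neighbour. This is no deadlock, because $\Hold$ is a mixed choice between absorbing the neighbour and being absorbed. \qed
\end{example}

\subsection{Configurations}

We relate target terms to source terms in three stages. The first two hide steps that are in conflict with no other step. Both use the following variant of a standard confluence argument \cite{grooteSellink96}.

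\begin{lemma}[Confluence]
\label{lem:confluence}
	Let $X$ and $Y$ be transition systems such that no step of $X$ removes a barb. Let $K \mapsto |K|$ map $Y$ to $X$ such that $K$ and $|K|$ have the same barbs. Let $\step_\bullet$ be a subset of the steps of $X$, and assume:
	\begin{enumerate}
		\item[(a)] If $T \step_\bullet T_1$ and $T \step T_2$, then $T_1 = T_2$, or $T_1 \step T_3$ and $T_2 \step_\bullet T_3$ for some $T_3$.
		\item[(b)] If $K \step K'$, then $|K|$ reaches $|K'|$ in at least one step.
		\item[(c)] If $|K| \step T$, then $K \step K'$ and $T \steps_\bullet |K'|$ for some $K'$.
	\end{enumerate}
	Then $\{ (T, K) \mid T \steps_\bullet |K| \}$ is a bisimulation.
\end{lemma}

\begin{proof}
	Let $T$ reach $|K|$ by $m$ $\bullet$-steps. By (b), every finite or infinite execution of $K$ is matched by an execution of $T$ that is at least as long. Now let $T \step T'$. Applying (a) along the $m$ steps gives one of two cases. Either $T'$ reaches $|K|$ by $m - 1$ $\bullet$-steps. Or $|K| \step T''$ and $T' \steps_\bullet T''$ for some $T''$, and then (c) yields $K \step K'$ with $T' \steps_\bullet |K'|$. So $K$ matches every finite execution of $T$. The first case decreases $m$, so an infinite execution of $T$ meets the second case infinitely often, and $K$ diverges. Finally, a barb of $T$ is a barb of $|K|$, and a barb of $K$ is reachable from $T$. Together with the matching of executions this gives equality of the reachable barbs.
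\end{proof}

The \emph{server names} are the names for recursion and the bound names $p, q, e, k, g, h, r$, with or without primes and indices. The \emph{thread names} are the names $w$ of tuples, of $\Pub$, and of tests that form a choice on their own. A step on a server or thread name is \emph{private}, written $\step_{\mathrm{p}}$. We now describe the terms that remain when all private steps have been performed.

\paragraph{Items and copies.}
An \emph{item} is an occurrence of a non-empty choice, a replication, an announcement, or a term $[x = y]P$ with $x \neq y$. Without unfolding replications, every source term $P$ can be brought by $\equiv$ into the form $(\nu \tilde{z})(E_1 \mid \ldots \mid E_m)$ with items $E_i$. To \emph{start} $P$ means to create fresh names for $\tilde{z}$, to create the items $E_i$, and to start $Q$ exactly $n + 1$ times for every $E_i$ of the form $!Q$. Each choice item gets a fresh node, with which we identify it.

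When $Q$ is started on behalf of an item $!Q$, the items of the above form of $Q$ make up a \emph{copy} of $!Q$, and $!Q$ is their \emph{home}. The \emph{descendants} of a copy are its items and, recursively, the descendants of all copies of its replication items. When the continuation of a choice is started, its items inherit the home of the choice, if there is one. In the target, the home is the replication whose binder for $r$ is in scope. A home is older than its items, so every item has a finite \emph{chain of homes}.

\paragraph{Publications, subscriptions, and candidates.}
A \emph{publication} is an output summand of a choice item. Let $\gamma$ be a summand of a choice item whose prefix is $\{ a_1(\tilde{x}_1), \ldots, a_j(\tilde{x}_j) \}[\psi]$. Consider a sequence $(\gamma, o_1, \ldots, o_i)$ with $0 \leq i \leq j$, in which each $o_l$ is a publication on $a_l$ that carries as many names as $\tilde{x}_l$. If $i < j$, it is a \emph{subscription} on $a_{i+1}$. If $i = j$ and the transmitted names satisfy $\psi$, it is a \emph{candidate}. The \emph{participants} $s_0, \ldots, s_j$ of a candidate are the choices that contain $\gamma, o_1, \ldots, o_j$. They need not be distinct.

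\begin{definition}[Configuration]
	A \emph{configuration} $K$ records the items, copies, publications, subscriptions, and candidates created so far, together with a target term $|K|$. This term is a restriction of a parallel composition of:
	\begin{itemize}
		\item the announcements among the items;
		\item registries $\Reg_a(A, B)$, where $A$ is a set of publications and $B$ a set of subscriptions on $a$. Such a registry is the choice $\Reg(a, p, q)$, where private steps forward any message on $p$ once to the server $!p(e)$ of each member of $A$, and any message on $q$ once to the server $!q(z)$ of each member of $B$;
		\item flags, and components $\Root$, $\Up$, $\Wait_c$, $\Hold_c$, and $\Chk_c^i$ with $i \leq j$, with their calls unfolded;
		\item the replicated inputs on server names, and \emph{junk}, that is, components that can never take part in a step.
	\end{itemize}
	Configurations are taken up to renaming of the created names.
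\end{definition}

Creating a choice $s$ adds $\Root(s)$ and $\co{s^\top}$. It also creates the publications of $s$, and each sequence $(\gamma)$ with $\gamma$ in $s$ that is a subscription or a candidate. Creating a publication or a subscription adds a registry with this single member. Creating a candidate $c$ adds $\Wait_c(s_0, \ldots, s_j)$. To \emph{deliver} a publication $o$ to a subscription $(\gamma, o_1, \ldots, o_i)$ means to create $(\gamma, o_1, \ldots, o_i, o)$ if this is a subscription or a candidate, and to create nothing otherwise.

\begin{figure}[tp]
\[
\begin{array}{lrcl}
	(\text{Merge}) & \Reg_a(A, B) \mid \Reg_a(A', B') & \step & \Reg_a(A \cup A', B \cup B'),\\
		& & & \text{delivering all pairs in } (A \times B') \cup (A' \times B)\\[0.3em]
	(\text{Get}) & \Wait_c(t, \tilde{u}) \mid \Root(t) & \step & \Hold_c(t, \tilde{u})\\[0.3em]
	(\text{Up}_1) & \Wait_c(t, \tilde{u}) \mid \Up(t, t') & \step & \Wait_c(t', \tilde{u}) \mid \Up(t, t')\\[0.3em]
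	(\text{Up}_2) & \Hold_c(t, u, \tilde{u}) \mid \Up(u, u') & \step & \Hold_c(t, u', \tilde{u}) \mid \Up(u, u')\\[0.3em]
	(\text{Same}) & \Hold_c(t, t, \tilde{u}) & \step & \Root(t) \mid \Wait_c(t, \tilde{u})\\[0.3em]
	(\text{Link}_1) & \Hold_c(t, u, \tilde{u}) \mid \Root(u) & \step & \Root(t) \mid \Wait_c(t, \tilde{u}) \mid \Up(u, t)\\[0.3em]
	(\text{Link}_2) & \Hold_c(t, u, \tilde{u}) \mid \Hold_{c'}(u, u', \tilde{u}') & \step & \Root(t) \mid \Wait_c(t, \tilde{u}) \mid \Up(u, t) \mid \Wait_{c'}(u, u', \tilde{u}')\\[0.8em]
	(\text{Take}) & \Chk_c^i(t) \mid \co{s_i^\top} & \step & \Chk_c^{i+1}(t)\\[0.3em]
	(\text{Fail}_1) & \Chk_c^i(t) \mid \co{s_i^\bot} & \step & \Fail_c^i(t) \mid \co{s_i^\bot}\\[0.3em]
	(\text{Fail}_2) & \Chk_c^i(t) & \step & \Fail_c^i(t) \quad \text{if } s_i \in \{ s_0, \ldots, s_{i-1} \}
\end{array}
\]
\caption{Steps of Configurations. New servers and junk are not shown.}
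\label{fig:rules}
\end{figure}

The configuration $K_S$ results from starting $S$. The steps of configurations are given in Figure~\ref{fig:rules}, and the barbs of $K$ are those of $|K|$. If (Take) is applied with $i = j$, the candidate $c$ \emph{fires}. This adds $\Root(t)$ and the flags $\co{s_0^\bot}, \ldots, \co{s_j^\bot}$, and it starts the continuations on the right-hand side of (\ref{eq:join}). Moreover, for each participant, it starts one new copy of every replication in the chain of homes of this participant. From now on all configurations are reachable from some $K_S$, and all target terms are reachable from translations and taken modulo $\equiv$.

\begin{lemma}[Private Steps]
\label{lem:private}
	We have $\enc{S} \steps_{\mathrm{p}} |K_S|$, and $\{ (T, K) \mid T \steps_{\mathrm{p}} |K| \}$ is a bisimulation.
\end{lemma}

\begin{proof}
	No clause of Figure~\ref{fig:encoding} depends on whether two source names are equal. So $\enc{P\sigma} = \enc{P}\sigma$ for every substitution $\sigma$ on source names.

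	By induction on $P$, private steps turn $\enc{P}$ into the components added by starting $P$. Indeed, a true match is passed by a private step and a false one is junk. A choice unfolds its calls of $\Reg$ and, for each join of size $0$ with a true guard, passes the tests and unfolds $\Wait_c$. A replication consumes its $n + 1$ messages $\co{g}$, and the induction hypothesis applies to the copies. The other cases are immediate. This proves the first claim. For the second we check the conditions of Lemma~\ref{lem:confluence}.

	(a) Each position of each message in Figure~\ref{fig:encoding} carries a name of a fixed kind. This includes the exchange between $\Pub$ and $\Sub$ for unequal lengths, since both sides begin with a node and a name $k$ and continue with source names. A received server name is used only as the subject of an output or passed on. Hence in every reachable term a server name has at most one input, which is replicated, and every output on it forms a choice on its own. A thread name is shared by at most two sequential threads, whose prefixes on it also form choices on their own. So a private step consumes only choices that no other step can consume, and it leaves the replicated inputs available. It therefore commutes with every other step.

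	(b) and (c). We list the steps of $|K|$ by their channel. There is no private step. A step on a source name is between two registries. A step on $t^{\get}$ is between $\Wait$ and $\Root$. A step on $t^{\up}$ is between $\Up$ and either $\Wait$ or $\Hold$. A step on $t^{\link}$ is between $\Hold$ and either $\Root$ or another $\Hold$. A step on $s^\top$ or $s^\bot$ is between a flag and $\Chk$. The only remaining steps are true tests of $\Hold$ and $\Chk$. These are exactly the left-hand sides in Figure~\ref{fig:rules}.

	It remains to see that private steps lead to the right-hand sides. Except for (Merge) and firing, they only transmit a tuple and unfold calls. In (Merge), the message $\out{q}{p'}$ reaches every subscription in $B$. Each of them sends its name $e$ on $p'$, and this reaches every publication in $A'$. The same holds for $\out{q'}{p}$, $B'$, and $A$. So each of the stated pairs runs exactly one exchange. The exchange ends in junk if the lengths differ, and otherwise unguards the next $\Sub$ or the tests of the guard. This is a delivery. The new servers on $p''$ and $q''$ forward to $A \cup A'$ and $B \cup B'$. When $c$ fires, each message $\co{k_l}$ unguards the translation of a continuation, which is started as shown above, and one message $\co{r}$. On the free name $r$ this message is junk. Otherwise it produces one $\co{g}$ in the home of $s_l$ and, through $h$, one message for the next home in the chain.
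\end{proof}

We regard $\Up(t, t')$ as an edge from $t$ to its parent $t'$. The \emph{owners} of a node $t$ are the components $\Root$, $\Up$, $\Hold$, and $\Chk$ whose first argument is $t$.

\begin{lemma}[Invariants]
\label{lem:invariants}
	Every configuration satisfies:
	\begin{enumerate}
		\item The registries on a name partition the publications and subscriptions created on it. A publication has been delivered to a subscription once if they are in the same registry, and never otherwise. In particular, no subscription or candidate is created twice.
		\item Every node has exactly one owner.
		\item The edges form a forest.
		\item If the component of a candidate has the arguments $(t, u_1, \ldots, u_l)$, then $s_0, \ldots, s_{j-l}$ lie in the tree of $t$, and $s_{j-l+i}$ lies in the tree of $u_i$ for $1 \leq i \leq l$.
		\item For every node $s$ there is exactly one of the following: a flag $\co{s^\top}$, a flag $\co{s^\bot}$, or an occurrence of $s$ among the participants $s_0, \ldots, s_{i-1}$ of some component $\Chk_c^i$.
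	\end{enumerate}
\end{lemma}

\begin{proof}
	By induction on the execution. Newly created objects satisfy all five claims.

	(1) Only (Merge) changes an existing registry, and it delivers exactly the pairs that it brings together. A sequence $(\gamma)$ is created only with its choice, and a longer sequence only by delivering its last publication to its prefix.

	(2) Every rule that consumes an owner of a node produces exactly one owner of the same node, and no rule produces any other owner of an existing node.

	(3) Only the rules (Link) add an edge, from $u$ to $t$. Before the step, $t$ and $u$ are owned by two different components, neither of which is $\Up$. By (2) they are distinct roots.

	(4) Trees are never split. The rules (Up) replace an argument by a node of the same tree. The rules (Same) and (Link) drop the second argument of $c$, which after the step lies in the tree of the first. All other argument lists are unchanged.

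	(5) Rule (Take) exchanges a flag for an occurrence. Failing and firing exchange each occurrence for one flag.
\end{proof}

The second stage makes the check of a candidate atomic. We write $\step_{\mathrm{c}}$ for steps by (Take) and (Fail), and call a configuration \emph{settled} if it has no component $\Chk$. Each $K_S$ is settled. In a settled configuration a choice is either \emph{live}, with the flag $\co{s^\top}$, or \emph{spent}, with the flag $\co{s^\bot}$. A spent choice stays spent. Settled configurations, ranged over by $L$, form a transition system with two kinds of steps:
\begin{itemize}
	\item An \emph{administrative step} is a step by (Merge), (Up), (Same), (Link), or by (Get) with non-empty $\tilde{u}$.
	\item A \emph{decision} of $c$ is a step by (Get) from $\Wait_c(t)$, followed by the at most $j + 1$ steps of the resulting check. If the participants of $c$ are pairwise distinct and live, $c$ fires. Otherwise the only effect, apart from junk, is to remove $\Wait_c(t)$.
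\end{itemize}

\begin{lemma}[Atomic Checks]
\label{lem:checks}
	The relation $\{ (K, L) \mid K \steps_{\mathrm{c}} L \text{ and } L \text{ is settled} \}$ is a bisimulation between configurations and settled configurations.
\end{lemma}

\begin{proof}
	By Lemma~\ref{lem:invariants}(2), two components $\Chk$ own different roots. By (3) and (4), they have no participant in common. Consider $\Chk_c^i(t)$. By (5), either $s_i$ occurs once among its own $s_0, \ldots, s_{i-1}$ and has no flag, or $s_i$ does not occur there and has exactly one flag. No other component can consume this flag. So $\Chk_c^i(t)$ has exactly one step, and no other step consumes any component that this step consumes. The effect of a rule depends only on the components that it consumes and on chains of homes, which never change. Hence the step commutes with every other step. This is condition (a) of Lemma~\ref{lem:confluence}. Conditions (b) and (c) hold for the inclusion map by the definition of the steps of settled configurations.
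\end{proof}

A candidate releases its lock after every unification, and asks for it once more in order to decide. This is why we obtain bisimilarity. If it could pass from its last unification directly to its check, then holding a lock would already exclude some competitors.

\subsection{Correctness}

The third stage reads a source term off a settled configuration. Let $D(L)$ be the parallel composition of all items of $L$ other than spent choices, under the restriction of all source names created so far. Starting a term $P$ contributes a term congruent to $P$, by induction on $P$ and ${!Q} \equiv Q \mid {!Q}$. In particular $D(K_S) \equiv S$.

\begin{lemma}[Soundness and Termination]
\label{lem:soundness}
	Let $L \step L'$. If this step fires a candidate then $D(L) \step D(L')$, and otherwise $D(L) = D(L')$. Every infinite execution of a settled configuration fires infinitely often.
\end{lemma}

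\begin{proof}
	A step that does not fire changes neither the items nor the set of live choices. If $c$ fires, its participants are distinct live choices that form the left-hand side of (\ref{eq:join}). They become spent and the right-hand side is started. The additional copies are absorbed by their replications. Hence $D(L) \step D(L')$.

	Consider an execution without firing. The items are fixed, so there are only finitely many nodes and publications, and finitely many possible subscriptions and candidates. By Lemma~\ref{lem:invariants}(1), each is created at most once. So only finitely many registries with a single member arise. Since (Merge) replaces two registries by one, it is applied finitely often. The rules (Link) give a parent to a node that had none, so they too are applied finitely often.

	After the last of these steps the forest is fixed and no candidate is created. Every further step belongs to one candidate. Rule (Same) shortens its argument list. The rules (Up) move one of its arguments closer to a root. Rule (Get) turns $\Wait$ into $\Hold$, which can now be undone only by (Same). A decision that does not fire removes its component. So each candidate has finitely many steps, and the execution is finite.
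\end{proof}

For the converse, a step of $D(L)$ might use copies of a replication that $L$ has not started. We show that the stock of copies always suffices.

\begin{lemma}[Enough Copies]
\label{lem:copies}
	If $D(L) \step S'$, then applying (\ref{eq:join}) to some live choices of $L$ turns $D(L)$ into a term congruent to $S'$. Moreover, $L$ and $D(L)$ have the same barbs.
\end{lemma}

\begin{proof}
	Call a copy \emph{intact} if none of its descendants is spent.

	\emph{Every replication item $R$ has at least $n + 1$ intact copies.} This holds when $R$ is created. When a candidate fires, each participant is a descendant of at most one copy of $R$. If it is, then $R$ is in its chain of homes, and a new copy of $R$ is started for this participant. So the number of intact copies does not decrease.

	\emph{An intact copy $W$ of $R = {!P}$ can be folded back.} By this we mean that deleting its descendants from $D(L)$ yields a congruent term. First, a name created with an intact copy occurs only in descendants of this copy. Indeed, a later item obtains such a name either from a replication item that contains it, and then it is a descendant itself, or from a participant of a firing candidate, and then the copy is no longer intact. Now use induction on $P$. The copies of the replication items of $W$ are intact and can be folded back. The items of $W$, under the restriction of the names created with $W$, then form a term congruent to $P$, which $!P$ absorbs.

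	By the usual normal form of reductions, the step $D(L) \step S'$ can be derived as follows. We unfold finitely many further copies, which we call \emph{virtual}, of replication items of $L$ or of earlier virtual copies. Then we apply (\ref{eq:join}) to a set $U$ of at most $n + 1$ choices and obtain a term congruent to $S'$. We count virtual copies when we speak of descendants. Take such a derivation with as few virtual copies as possible. Then every virtual copy has a descendant in $U$, since otherwise it could be omitted together with its descendants.

	Suppose that there is a virtual copy. The first one, $V$, is a copy of an item $R$ of $L$. Since $V$ has a descendant in $U$, at most $n$ other copies of $R$ have one. So some intact copy $W$ of $R$ in $L$ has no descendant in $U$, and hence no virtual descendant. Fold $W$ back. Rename the names created with $V$ to those of $W$, so that the items of $V$ become the items of $W$. Then unfold afresh the copies that were nested in $W$. The result is $D(L)$ extended by the former virtual copies other than $V$. These operations change the choices in $U$ only by renaming bound names, and they can equally be performed after the step. So we have derived the same step with fewer virtual copies, a contradiction. Thus $U$ consists of live choices of $L$.

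	A barb of $L$ is clearly a barb of $D(L)$. The converse follows by the same argument, with $U$ consisting of one announcement.
\end{proof}

\begin{lemma}[Completeness]
\label{lem:completeness}
	If $D(L) \step S'$, then $L$ reaches in at least one step some $L'$ with $D(L') \equiv S'$.
\end{lemma}

\begin{proof}
	By Lemma~\ref{lem:soundness}, administrative steps lead from $L$ to some $L_1$ that has no administrative step, and $D(L_1) = D(L)$. We first describe $L_1$.

	There is at most one registry on each name, since (Merge) does not apply. By Lemma~\ref{lem:invariants}(1), every publication has been delivered to every created subscription on the same name.

	There is no component $\Hold_c(t, u, \tilde{u})$. For $u = t$, rule (Same) would apply. For $u \neq t$, the owner of $u$ is $\Root$, $\Up$, or another $\Hold$, because $L_1$ is settled, and one of $(\text{Link}_1)$, $(\text{Up}_2)$, and $(\text{Link}_2)$ would apply. So for a component $\Wait_c(t, \tilde{u})$, the owner of $t$ is $\Root(t)$ or $\Up(t, t')$. The latter would enable $(\text{Up}_1)$. Hence it is $\Root(t)$, and $\tilde{u}$ is empty, because otherwise (Get) would be an administrative step. Thus every candidate that has been created and not yet decided can be decided in $L_1$.

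	By Lemma~\ref{lem:copies}, the step to $S'$ is performed by summands $\gamma, o_1, \ldots, o_j$ of distinct live choices of $L_1$. So $c = (\gamma, o_1, \ldots, o_j)$ is a candidate. The sequence $(\gamma)$ was created with its choice, and since all deliveries have taken place, induction on $i$ shows that each $(\gamma, o_1, \ldots, o_i)$ has been created. The candidate $c$ has not been decided, because after a decision its participants would include a spent choice or a repetition. Deciding $c$ in $L_1$ fires it and yields $L'$ with $D(L') \equiv S'$.
\end{proof}

We prove validity for an equivalence that is finer than $\approx$, because it also takes translated observers into account. For arbitrary target terms, let $T \asymp T'$ if
\[
	(\nu \tilde{z})(T \mid \enc{R}) \approx (\nu \tilde{z})(T' \mid \enc{R}) \qquad \text{for all source terms } R \text{ and all source names } \tilde{z}.
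\]

\begin{theorem}[Encoding from $\J_n$ into $\pi^=$]
\label{thm:encoding}
	For every $n \geq 1$, the encoding in Figure~\ref{fig:encoding} is homomorphic, and it is valid with respect to $\asymp$ and with respect to $\approx$. Moreover, $S \approx \enc{S}$ for every $S \in \J_n$.
\end{theorem}

\begin{proof}
	By Lemmas~\ref{lem:soundness}, \ref{lem:copies}, and \ref{lem:completeness}, the relation $\{ (L, S) \mid D(L) \equiv S \}$ is a bisimulation. Say that $T$ \emph{represents} $S$ if there are $K$ and a settled $L$ with
	\[
		T \steps_{\mathrm{p}} |K|, \qquad K \steps_{\mathrm{c}} L, \qquad D(L) \equiv S .
	\]
	By Lemmas~\ref{lem:private} and \ref{lem:checks}, representation is a composition of three bisimulations and hence a bisimulation. Taking $K = L = K_S$ shows that $\enc{S}$ represents $S$. So $S \approx \enc{S}$, which implies divergence reflection and success sensitiveness.

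	Let $T$ represent $S'$, where $K$ is reachable from $K_{S_0}$. Place $K_R$ beside $K$ and $L$, and count $\tilde{z}$ among the created names. The resulting configurations are reachable from $K_{(\nu \tilde{z})(S_0 \mid R)}$ and show that $(\nu \tilde{z})(T \mid \enc{R})$ represents $(\nu \tilde{z})(S' \mid R)$. The translation $(\nu \tilde{z})(\enc{S'} \mid \enc{R})$ represents the same term. Hence $T \asymp \enc{S'}$.

	If $S \steps S'$, then $\enc{S} \steps T$ for some $T$ that represents $S'$. If $\enc{S} \steps T$, then $S \steps S'$ for some $S'$ that $T$ represents. In both cases $T \asymp \enc{S'}$, which gives operational correspondence. Taking $R = \nil$ shows that $\asymp$ is contained in $\approx$. So $\asymp$ respects success, and operational correspondence holds for $\approx$ as well.

	Compositionality and homomorphism can be read off Figure~\ref{fig:encoding}. Name invariance holds because $\enc{S\sigma} = \enc{S}\sigma$ for every $\sigma$.
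\end{proof}

Soundness holds here in its strong form: every derivative of $\enc{S}$ is itself equivalent to the translation of a derivative of $S$, so there are no partially committed states.

The bound $n$ was used only in Lemma~\ref{lem:copies}, to find an intact copy without a descendant in $U$. If replication is restricted to terms $!\alpha.P$ with a join $\alpha$, then a copy can take part in a step only as its unique receiver. So at most one copy meets $U$, and the theorem holds for this language with joins of unbounded size and a single encoding.

\begin{corollary}[Collapse]
\label{cor:collapse}
	The calculus $\pi_\omega$ and every $\J_n$ have homomorphic valid encodings into $\pi^=$ and into $\pi_2$ that satisfy $S \approx \enc{S}$. In particular, for every $d \geq 2$ there is a homomorphic valid encoding from $\pi_{d+1}$ into $\pi_d$, whereas there is none between their fragments with separate choice.
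\end{corollary}

\begin{proof}
	The claim for $\pi^=$ is Theorem~\ref{thm:encoding}, since $\pi_\omega$ is a fragment of $\J_1$. The encoding uses match only in the abbreviation for tests. For the target $\pi_2$ we follow \cite{carboneMaffeis03} and let $\test{x = y}.P + M$ stand for $(\nu w)\big( \co{w \cdot x} \mid (w \cdot y.P + M) \big)$. As before, the test is a single step that is enabled iff $x = y$, and its output has no other possible partner. The proofs use nothing else about tests. The last sentence follows from $\pi_2 \subseteq \pi_d$ and Theorem~\ref{thm:separation}.
\end{proof}


\section{Related Work and Outlook}
\label{sec:conclusions}

We first compare our results with the known separations and encodings, and then state what they leave open.

\subsection{Related Work}

Gorla \cite{gorla10} separates the levels of polyadic synchronisation by the number of names that a calculus can compare in one step. Given-Wilson and Legay \cite{givenWilsonLegay15} separate joins from binary communication by the number of processes in one step. Both arguments restrict $\asymp$, and Corollary~\ref{cor:collapse} shows that neither number separates calculi once this restriction is dropped. The particular binary languages of \cite{givenWilsonLegay15} have no choice and are not among our targets. Laneve and Vitale \cite{laneveVitale10} prove that the size of joins gives a strict hierarchy over CCS. Our encoding relies on name passing and match, and shows that their hierarchy does not extend to a target with these features.

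Carbone and Maffeis \cite{carboneMaffeis03} state the strictness of the polyadic hierarchy for what they call sensible encodings, by way of a matching problem between clients and servers. We do not use this result. Our encoding is homomorphic, commutes with all substitutions of source names, and preserves termination and announcements. So in the presence of mixed choice, strictness above level two cannot follow from these requirements alone. It needs a further restriction, for instance on the channels that a translation may expose or on interactions among clients. Theorem~\ref{thm:separation} confirms the hierarchy for calculi without self-dual choice, with no assumption on $\asymp$ beyond respecting success. The fact that match cannot be encoded in the $\pi$-calculus without match \cite{carboneMaffeis03, petersYonovaNestmann14} is not affected, and it explains why our targets are $\pi^=$ and $\pi_2$ and not $\pi_1$.

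The role of self-dual choices in \S~\ref{sec:separation} is taken from Peters and Yoshida \cite{petersYoshida22}, who use it to analyse mixed sessions. The counting in Theorem~\ref{thm:separation} is a fooling-set argument as in communication complexity \cite{kushilevitzNisan97}.

The closest encodings are the following. Nestmann \cite{nestmann00} guards each choice by a Boolean lock, and our flags are such locks. Peters and Nestmann \cite{petersNestmann12} encode mixed choice into the asynchronous $\pi$-calculus with match. They avoid divergence by pairing each input with each output once, and they restrict observers to translated ones. We use both ideas. Their pairing is done by coordinators in the translation of the parallel operator, whereas our registries build a tree at run time. Hatzel et al.\ \cite{hatzel15}, following Parrow and Sj\"odin \cite{parrowSjodin92}, encode the multiway synchronisation of CSP with the help of a top-level context. They obtain bisimilarity with a central coordinator and coupled similarity with a decentralised one. Fournet and Gonthier \cite{fournetGonthier96} reduce large joins to binary ones in the join-calculus, where all receivers on a name belong to one definition, so that there is nothing to discover.

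Our locks form a concurrent union--find structure, as in \cite{andersonWoll91} and in the forwarder trees of the fusion machine \cite{gardner02}. Those constructions avoid cycles by ordering the nodes. Here the mixed choice in $\Hold$ takes the place of the order.

\subsection{Summary and Outlook}

Under Gorla's criteria, neither longer channels nor larger joins add expressive power to the $\pi$-calculus with mixed choice and match, even if parallel composition is translated homomorphically. For polyadic synchronisation and homomorphic encodings, the existence of a hierarchy above level two depends on whether a choice can communicate with its own copy. The table summarises this, where $<$ means that there is a homomorphic valid encoding only from left to right and $\simeq$ that there is one in both directions.

\begin{center}
\begin{tabular}{ll}
	separate choice, or asynchronous: & $\pi_1 < \pi_2 < \pi_3 < \cdots$\\[0.3em]
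	mixed choice: & $\pi^= \simeq \pi_2 \simeq \pi_3 \simeq \cdots \simeq \pi_\omega \simeq \J_1 \simeq \J_2 \simeq \cdots$
\end{tabular}
\end{center}

The encoding has two limitations. First, it preserves announcements but not barbs on channels, because a registry offers both directions and outlives its members. So it does not meet the stronger criterion of barb sensitiveness used in \cite{petersYoshida22}, and we make no claim about observers that are not translations. Second, choices that share a lock are decided one after another, even if their source steps are independent. It would be interesting to know whether the hierarchy of joins reappears for encodings that must preserve causality. We also leave open whether joins without guards have a homomorphic valid encoding into the $\pi$-calculus with mixed choice but without match.


\begin{thebibliography}{99}

\bibitem{andersonWoll91} R.~J. Anderson and H. Woll. Wait-free parallel algorithms for the union-find problem. In \emph{Proc.\ STOC}, 1991.

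\bibitem{carboneMaffeis03} M. Carbone and S. Maffeis. On the expressive power of polyadic synchronisation in $\pi$-calculus. \emph{Nordic Journal of Computing}, 10(2), 2003.

\bibitem{fournetGonthier96} C. Fournet and G. Gonthier. The reflexive CHAM and the join-calculus. In \emph{Proc.\ POPL}, 1996.

\bibitem{gardner02} P. Gardner, C. Laneve, and L. Wischik. The fusion machine. In \emph{Proc.\ CONCUR}, 2002.

\bibitem{givenWilsonLegay15} T. Given-Wilson and A. Legay. On the expressiveness of joining. In \emph{Proc.\ ICE}, 2015. arXiv:1508.04854.

\bibitem{gorla10} D. Gorla. Towards a unified approach to encodability and separation results for process calculi. \emph{Information and Computation}, 208(9):1031--1053, 2010.

\bibitem{grooteSellink96} J.~F. Groote and M.~P.~A. Sellink. Confluence for process verification. \emph{Theoretical Computer Science}, 170:47--81, 1996.

\bibitem{hatzel15} M. Hatzel, C. Wagner, K. Peters, and U. Nestmann. Encoding CSP into CCS. In \emph{Proc.\ EXPRESS/SOS}, 2015. arXiv:1508.06712.

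\bibitem{kushilevitzNisan97} E. Kushilevitz and N. Nisan. \emph{Communication Complexity}. Cambridge University Press, 1997.

\bibitem{laneveVitale10} C. Laneve and A. Vitale. The expressive power of synchronizations. In \emph{Proc.\ LICS}, pages 382--391, 2010.

\bibitem{nestmann00} U. Nestmann. What is a ``good'' encoding of guarded choice? \emph{Information and Computation}, 156:287--319, 2000.

\bibitem{palamidessi03} C. Palamidessi. Comparing the expressive power of the synchronous and asynchronous $\pi$-calculi. \emph{Mathematical Structures in Computer Science}, 13(5):685--719, 2003.

\bibitem{parrowSjodin92} J. Parrow and P. Sj\"odin. Multiway synchronization verified with coupled simulation. In \emph{Proc.\ CONCUR}, 1992.

\bibitem{petersNestmann12} K. Peters and U. Nestmann. Is it a ``good'' encoding of mixed choice? In \emph{Proc.\ FoSSaCS}, 2012. Technical report: arXiv:1201.1410.

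\bibitem{petersYonovaNestmann14} K. Peters, T. Yonova-Karbe, and U. Nestmann. Matching in the pi-calculus. In \emph{Proc.\ EXPRESS/SOS}, EPTCS 160, pages 16--29, 2014.

\bibitem{petersYoshida22} K. Peters and N. Yoshida. On the expressiveness of mixed choice sessions. In \emph{Proc.\ EXPRESS/SOS}, 2022; technical report on arXiv, August 2022. Journal version: Mixed choice in session types, \emph{Information and Computation}, 298:105164, 2024.

\bibitem{sangiorgiWalker01} D. Sangiorgi and D. Walker. \emph{The $\pi$-Calculus: A Theory of Mobile Processes}. Cambridge University Press, 2001.

\end{thebibliography}

\end{document}
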